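\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calf}{{\cal F}}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\vep}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\halmos}{\quad\hfill\mbox{$\Box$}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\huge Isotonic regression and Grenander's estimator\\[2mm] are uniformly inefficient}

\vskip0.8cm
{\small
{\bf Abstract: }
We consider estimation of a monotone function under the loss $|x|^p$, $p>1$. We show that an explicit local average of the maximum likelihood estimator lowers its risk by a factor $\rho<1$ which does not depend on the function, the point or the noise level. In Gaussian white noise this is an exact inequality and requires nothing but monotonicity. It carries over, uniformly, to isotonic regression and to Grenander's density estimator. Hence Grenander's estimator is not locally asymptotically minimax, however the shrinking neighbourhoods are chosen. For bounded monotone regression and $1<p<3$ we prove that the minimax risk has an exact asymptotic constant, and that least squares does not attain it. The proof treats the jumps of the estimator as estimated change points and moves them by contiguous shifts.

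{\bf Key words: } monotone functions, convex minorant, change points, contiguity, equivariance, asymptotic admissibility, exact minimax constants.

{\bf MSC: \quad 62 G 20 , 62 C 15 , 62 C 20 , 62 G 07}
}

\vskip0.8cm
We consider estimation of a function $f$ which is only known to be monotone. The standard estimator, obtained by least squares or by maximum likelihood, is the slope $\wh f$ of the greatest convex minorant of a cumulative sum diagram. It is called isotonic regression in the regression model, and Grenander's estimator [G~56] in the case of a decreasing density. Many results say that $\wh f$ is optimal up to a numerical factor. We ask whether it is asymptotically optimal without such a factor, as maximum likelihood is in regular parametric models. The answer is no. In white noise we construct an estimator $\wt f$ with
\begin{equation}\label{announce}
E\,|\wt f(t)-f(t)|^p\;\le\;\rho\;E\,|\wh f(t)-f(t)|^p
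\end{equation}
where one constant $\rho<1$ serves for all monotone $f$, all points $t$ and all noise levels. We then transfer (\ref{announce}) to regression and to density estimation.

The limit law of $\wh f(t)$ at rate $n^{-1/3}$ is due to Prakasa Rao [P~69] and Brunk [B~70]. Birg\'e [B~89] and Zhang [Z~02] gave global risk bounds of the minimax order. The known local minimax bounds reproduce the rate of the limit law and its dependence on $f$, but with a smaller constant, see [GJ~14]. Cator [C~11] proved that $\wh f(t)$ has the best rate at each individual monotone function. Chatterjee [C~14] proved that, for summed squared errors, no estimator beats least squares everywhere by more than a universal factor. To our knowledge it has remained open whether the gap in the constants is a weakness of the lower bounds or of the estimator.

Two kinds of improvement are known, and neither decides this question. First, smoothing ([VL~03], see also the interpolation proposed in [OF~17]) or averaging over subsamples ([BDS~19]) can lower the risk at a fixed differentiable function. Such a gain may be superefficiency: [BDS~19] show that their estimator pays for it at neighbouring functions. Second, at a fixed sample size, complete class theorems going back to Sacks [S~63] rule out admissibility of estimators which are not smooth in the data. This argument gives no gain which persists as $n\to\infty$.

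Our method comes from change point estimation. Ibragimov and Khasminskii [IH~81] showed that the maximum likelihood estimator for the location of a jump is beaten by an average over locations. H\"opfner and Kutoyants [HK~10] obtained local asymptotic minimax results for the switching time of a periodic signal in a diffusion. They use that shifting a discontinuous signal by $u$ changes the law by $O(\sqrt{|u|})$ in Hellinger distance ([HK~10, lemma 5.1]). They then pass to the shifted laws by contiguity and equivariance, and average over a uniformly distributed shift ([HK~10, 5.3, 5.8, 5.9]).

We apply this scheme to the jumps of the estimator $\wh f$. A bounded monotone function, however irregular, moves by $O(\sqrt{|u|})$ in $L^2$ when it is shifted by $u$. So a jump of $\wh f$ can be moved from one side of $t$ to the other by a contiguous change of measure, and its position is almost uniformly distributed near $t$. If we average $\wh f$ over a window of relative width $\vep$, Jensen's inequality yields a gain of order $\vep$. The lack of uniformity costs only $\vep^{4/3}$, up to logarithms. Two further difficulties have to be handled: the window must be chosen from the data, and $f$ may be arbitrarily steep outside a small neighbourhood of $t$. We also use the switch relation of Groeneboom [G~85] and renormalization in the spirit of Donoho and Low [DL~92]. Shift arguments for the location of an extremum appear, for stationary processes, in Samorodnitsky and Shen [SS~13].

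Section 1 defines the estimator and states the results. Section 2 gives bounds for convex minorants. Section 3 constructs the contiguous shift and is the core of the paper. Section 4 contains the convergence result by which we leave the white noise model. The theorems of section 1 are proved in section 5.

\section*{1~ Statement of the statistical results}

A {\em diagram} is a lower semicontinuous function $Y:\R\to(-\infty,\infty]$. Diagrams which differ by a constant are identified. We write $\check Y$ for the supremum of the affine minorants of $Y$, and $\wh f$ for the right derivative of $\check Y$. To the left and to the right of the interval where $\check Y$ is finite we put $\wh f=-\infty$ and $\wh f=+\infty$. Given a noise level $\si$ and a number $0<\vep\le\frac14$, define
\begin{equation}\label{tau}
\Delta(t,r):=\check Y(t+r)+\check Y(t-r)-2\check Y(t)\;,\qquad
\tau(t):=\sup\{r>0:\Delta(t,r)\le\si\sqrt r\,\}\;,
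\end{equation}
\begin{equation}\label{est}
\wt f(t):=\frac{\check Y(t+h)-\check Y(t-h)}{2h}\qquad\mbox{with}\quad h:=\vep\,\tau(t)\;.
\end{equation}
Thus $\wt f(t)$ is the mean of $\wh f$ over $[t-h,t+h]$. It is computed from $\wh f$ and $\si$ alone. The random length $\tau(t)$ is an empirical version of the local scale
\begin{equation}\label{scale}
a(t):=\sup\{r>0:\;f(t+r)-f(t-r)\le\si/\sqrt r\,\}
\end{equation}
of the true function.

In the white noise model, $f:\R\to[-\infty,\infty]$ is nondecreasing and not constant, $F$ is a primitive of $f$, and we observe the diagram $Y=F+\si W$ with two-sided standard Brownian motion $W$. Observation on an interval is the special case where $f=-\infty$ to its left and $f=+\infty$ to its right. In particular, all nondecreasing real functions on $[0,1]$ are covered, constants included.

{\bf 1.1 Theorem: } Let $p>1$. There are constants $\vep_0>0$ and $\kappa>0$, depending only on $p$, with the following property. In the white noise model, for all $0<\vep\le\vep_0$, all $\si>0$, all $f$ as above and all interior points $t$ of $\{|f|<\infty\}$,
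$$
E\,|\wt f(t)-f(t)|^p\;\le\;(1-\kappa\vep)\;E\,|\wh f(t)-f(t)|^p\;<\;\infty\;.
$$

This will be proved in 5.1. The function $f$ may be flat near $t$, or have a jump at $t$. For the rest of this section we fix $p>1$, $0<\vep\le\vep_0$ and a number $\rho$ with $1-\kappa\vep<\rho<1$.

In the regression model we observe
$$
y_i=\theta_i+\si e_i\;,\quad 1\le i\le n\;,\qquad\theta_1\le\ldots\le\theta_n\;.
$$
Here $\si$ is known, and the $e_i$ are iid with mean $0$, variance $1$ and $E|e_1|^q<\infty$ for some $q>\max(p,2)$. The diagram interpolates the points $(i,y_1+\ldots+y_i)$, $0\le i\le n$, linearly and equals $+\infty$ outside $[0,n]$. Then $\wh\theta_i:=\wh f(i-\frac12)$ is the isotonic least squares estimator, and we put $\wt\theta_i:=\wt f(i-\frac12)$. Let $f=\theta_i$ on $(i-1,i]$, with infinite values outside $(0,n]$. Then $a_i:=a(i-\frac12)\ge\frac12$ is the effective number of observations for $\theta_i$.

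{\bf 1.2 Theorem: } There are $N_0$ and $C$, depending only on $p,\vep,\rho$ and the law of $e_1$, such that the following holds for all $n$, $\si$ and all nondecreasing $\theta$.

a)~ If $a_i\ge N_0$, then $\;E|\wt\theta_i-\theta_i|^p\le\rho\,E|\wh\theta_i-\theta_i|^p$.

b)~ We have
$$
\sum_{i=1}^nE|\wt\theta_i-\theta_i|^p\;\le\;\rho\sum_{i=1}^nE|\wh\theta_i-\theta_i|^p\;+\;C\si^p\Big(1+\frac{\theta_n-\theta_1}{\si}\Big)\;.
$$

The proof is in 5.2. So least squares fails to be asymptotically minimax on any class of bounded range on which its maximal summed risk tends to infinity. For the full class we can say more. Take Gaussian errors, fix $V>0$ and $\si$, and put
$$
r_n(\theta^*):=\sup_{0\le\theta_1\le\ldots\le\theta_n\le V}\;\frac1n\sum_{i=1}^nE|\theta^*_i-\theta_i|^p\;,\qquad R_n:=\inf_{\theta^*}r_n(\theta^*)\;,
$$
where the infimum is over all estimators. Let $\phi(T)$ be the minimax risk for nondecreasing $f:[0,T]\to[0,T]$ in white noise of level $1$, under the loss $\int_0^T|f^*-f|^p$.

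{\bf 1.3 Theorem: } Let $1<p<3$.

a)~ The constant $C_p:=\sup_{T>0}\phi(T)/T$ is positive and finite, and
$$
R_n\;=\;(C_p+o(1))\,\Big(\frac{V\si^2}{n}\Big)^{p/3}\;,\qquad n\to\infty\;.
$$

b)~ Least squares does not attain this constant: $\;\liminf_n r_n(\wh\theta)/R_n\ge1/\rho>1$. The same is true if $\wh\theta$ is truncated to $[0,V]$.

This will be proved in 5.3. Finally, let $X_1,\ldots,X_n$ be iid with a nonincreasing density $g$ on $(0,\infty)$. The diagram is minus the empirical distribution function on $[0,\infty)$, and $+\infty$ on $(-\infty,0)$. Then $\wh g:=-\wh f$ is Grenander's estimator. We put $\wt g(t):=-\wt f(t)$, computed with the estimated noise level $\wh\si=(\wh g(t)/n)^{1/2}$. For $t>0$ with $g(t)>0$, define $a(t)$ from $f=-g$ and $\si=(g(t)/n)^{1/2}$, and call $N:=n\,g(t)\,a(t)$ the effective number of observations.

{\bf 1.4 Theorem: } a)~ There is $N_0$, depending only on $p,\vep,\rho$, such that for all $n,g,t$ with $N_0\le N\le n/N_0$
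\begin{equation}\label{gren}
E\,|\wt g(t)-g(t)|^p\;\le\;\rho\;E\,|\wh g(t)-g(t)|^p\;.
\end{equation}

b)~ Let $g_0$ be a nonincreasing density which is positive and continuous at $t$, and not constant in any neighbourhood of $t$. Let ${\cal G}_n$ be any sets of nonincreasing densities which shrink to $g_0$ in total variation. Then for all large $n$, (\ref{gren}) holds for every $g\in{\cal G}_n$.

The proof is in 5.4. Part b) covers the classical case $g_0'(t)<0$ with all its contiguous alternatives. The gain over Grenander's estimator is therefore not paid for at any nearby density.

{\bf 1.5 Remark: } We do not compute $\kappa$ or $C_p$, and we do not claim that $\wt f$ is itself efficient. The case $p=1$ is not covered, since the proof uses strict convexity of the loss. The vector $\wt\theta$ is not claimed to be monotone, but sorting it does not increase the loss in 1.2~b).

\section*{2~ Bounds for the convex minorant}

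We work at the point $t=0$ and write $\Delta(r)$, $\tau$ for $\Delta(0,r)$, $\tau(0)$. The first lemma is deterministic. Define the inverse of $\wh f$ by
$$
U(\la):=\inf\{s:\wh f(s)>\la\}\in[-\infty,\infty]\;,\qquad\la\in\R\;.
$$

{\bf 2.1 Lemma: } Let $\check Y$ be finite near $0$, and $0<\tau<\infty$.

a)~ For $r<\tau$ we have $\Delta(r)\le\si r/\sqrt\tau$. For $0<h<\tau/2$ we have $\wh f(h)-\wh f(-h)\le2\si/\sqrt\tau$.

b)~ Let $\si=1$. If $Y'$ is a diagram with $Y-\eta\le Y'\le Y+\eta$, then its length $\tau'$ satisfies $\sqrt{\tau'}\ge\sqrt\tau-16\eta$.

c)~ For all but countably many $\la$, the function $Y(s)-\la s$ has a minimizer if and only if $U(\la)$ is finite, and then $U(\la)$ is its only minimizer. For $s<s'$ and $\la\notin\{\wh f(s),\wh f(s')\}$,
\begin{equation}\label{switch}
\wh f(s)<\la<\wh f(s')\quad\Longleftrightarrow\quad s<U(\la)\le s'\;.
\end{equation}

d)~ If $u<t<v$ and $Y(u)$, $Y(v)$ are finite, then
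$$
\inf_{s\ge t}\frac{Y(s)-Y(u)}{s-u}\;\le\;\wh f(t)\;\le\;\sup_{s\le t}\frac{Y(v)-Y(s)}{v-s}\;.
$$

{\bf Proof: } a)~ By convexity, $\Delta(r)/r$ is nondecreasing. Compare $r$ with points of the set in (\ref{tau}) which tend to $\tau$. This gives the first bound. Convexity also gives $\Delta(2h)\ge h(\wh f(h)-\wh f(-h))$, whence the second.

b)~ We may assume $\sqrt\tau\ge16\eta>0$. The minorants differ by at most $\eta$. For $\sqrt r=\sqrt\tau-8\eta$, part a) gives
$$
\Delta'(r)\;\le\;\frac r{\sqrt\tau}+4\eta\;=\;\sqrt r-8\eta\,\frac{\sqrt r}{\sqrt\tau}+4\eta\;\le\;\sqrt r\;.
$$

c)~ Exclude the slopes of the affine pieces of $\check Y$. Then $\check Y(s)-\la s$ has the unique minimizer $U(\la)$ if this is finite, and no minimizer otherwise. The functions $Y(s)-\la s$ and $\check Y(s)-\la s$ have the same infimum. So a minimizing sequence for the first is one for the second, and it converges to $U(\la)$ if this is finite. Lower semicontinuity gives the first claim. Relation (\ref{switch}) follows from right continuity of $\wh f$.

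d)~ If $\la<\wh f(t)$, then $\check Y(s)-\la s$ increases strictly on $[t,\infty)$. As in c), the infimum of $Y(s)-\la s$ is then its infimum over $s\le t$, and this is at most $Y(v)-\la v$. Hence the supremum in d) is at least $\la$. The lower bound is symmetric.\halmos

The estimators are equivariant. With $a=a(t)$, replace $Y$ and $f$ by
\begin{equation}\label{norm}
s\mapsto\frac{Y(t+as)-Y(t)-f(t)\,as}{\si\sqrt a}\qquad\mbox{and}\qquad s\mapsto\frac{\sqrt a}{\si}\,\big(f(t+as)-f(t)\big)\;.
\end{equation}
This moves $t$ to $0$, turns the noise level into $1$, divides $\tau$ by $a$, and multiplies both estimation errors by $\sqrt a/\si$. By (\ref{scale}), the new function belongs to the class $\calf$ of nondecreasing $f:\R\to[-\infty,\infty]$ with
$$
f(0)=0\;,\qquad f(r)-f(-r)\le1\;\;\mbox{for }0<r<1\;,\qquad f(r)-f(-r)\ge1\;\;\mbox{for }r>1\;.
$$
By Helly's theorem, $\calf$ is sequentially compact for pointwise convergence. For $f\in\calf$ we take $F(s)=\int_0^sf\ge0$. We have $|f|\le1$ on $(-1,1)$, and there is a level $\la_0$ with
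\begin{equation}\label{level}
|\la_0|\le\tfrac12\;,\qquad f(r)\ge\la_0+\tfrac12\;\mbox{ and }\;f(-r)\le\la_0-\tfrac12\quad\mbox{for all }r>1\;.
\end{equation}
In the rest of this section and in section 3, $f\in\calf$ and $Y=F+W$. The positive constants $c,C$ may change from line to line, and never depend on $f$.

{\bf 2.2 Lemma: } Almost surely, $\check Y$ is finite near $0$ and differentiable at $0$. For $x\ge1$,
$$
P\big(|\wh f(\tfrac12)|+|\wh f(-\tfrac12)|>x\big)\le Ce^{-cx^2}\;,\qquad P(\tau<1/x)+P(\tau>x)\le Ce^{-cx}\;.
$$

{\bf Proof: } The variable $\xi:=\sup_s(|W(s)|-|s|/4)$ has an exponential tail. By (\ref{level}),
$$
Y(s)\;\ge\;\la_0s+|s|/4-1-\xi\;.
$$
The right hand side is convex, so it is a lower bound for $\check Y$ too. Since $\check Y(0)\le0$, we obtain $\Delta(x)\ge x/2-2-2\xi$. This bounds $P(\tau>x)$.

Lemma 2.1~d) with $v=\frac34$ gives
$$
\wh f(\tfrac12)\;\le\;1+\sup_{s\le1/2}\frac{|W(v)-W(s)|}{v-s}\;,
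$$
and there is a symmetric lower bound for $\wh f(-\frac12)$. These suprema have Gaussian tails. If $\tau<r\le\frac12$, then $r^{-1/2}<\Delta(r)/r\le\wh f(\frac12)-\wh f(-\frac12)$. This bounds $P(\tau<1/x)$.

If $\check Y$ had a kink at $0$, then $0$ would minimize $Y(s)-\la s$ for some $\la$, by 2.1~c). The law of the iterated logarithm excludes this.\halmos

\section*{3~ A contiguous shift of the path}

A shift of the whole path may produce a singular law, since $f$ can be infinite outside $[-1,1]$. We therefore shift only the central part of the path, and lift the rest slightly so that the minimizers follow the shift. Write $\|W\|$ for the H\"older seminorm of order $\frac13$ on $[-1,1]$. It has a Gaussian tail by Fernique's theorem.

{\bf 3.1 Lemma: } Let $M\ge1$ and $|u|\le\frac1{16}$. There is a path $W'$, a measurable function of $W$ whose law is equivalent to that of $W$, such that $Y':=F+W'$ has the following properties on the event $\{\|W\|\le M\}$.

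a)~ $|Y'-Y|\le12M|u|^{1/3}$ wherever $F$ is finite.

b)~ If $|\la|\le M$ and $Y(s)-\la s$ is minimal at a point $U\in[-\frac1{16},\frac1{16}]$, then $Y'(s)-\la s$ is minimal at $U+u$.

Moreover, for every measurable set $A$ of paths,
\begin{equation}\label{contig}
P(Y'\in A\,,\;\|W\|\le M)\;\le\;\exp\{CM^2|u|^{1/3}\}\;P(Y\in A)\;.
\end{equation}

{\bf Proof: } 1)~ We take $u>0$; the other case is symmetric. Let $I=[-\frac12,\frac12]$. Cut out the increments of $Y$ on $[\frac12-u,\frac12]$ and reinsert them at $-\frac12$. The resulting path $Y^\circ$ equals $Y$ outside $I$, and
$$
Y^\circ(s)=Y(s-u)+k\quad\mbox{on }[-\tfrac12+u,\tfrac12]\;,\qquad k:=Y(\tfrac12)-Y(\tfrac12-u)\;.
$$
On $\{\|W\|\le M\}$, the oscillation of $Y$ over subintervals of $I$ of length $u$ is at most $\omega:=2Mu^{1/3}$. Hence $|k|\le\omega$ and $|Y^\circ-Y|\le2\omega$. Let $\psi(s)$ be $0$ for $|s|\le\frac18$, equal to $1$ for $|s|\ge\frac14$, and linear in between. Put
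$$
Y':=Y^\circ+4\omega\,\psi\;.
$$
This gives a).

2)~ Let $m=Y(U)-\la U$ be the minimum in b). For $|s|\le\frac14$,
$$
Y'(s)-\la s\;\ge\;Y(s-u)-\la(s-u)+k-\la u\;\ge\;m+k-\la u\;,
$$
with equality at $s=U+u$, where $\psi$ vanishes. For $|s|\ge\frac14$ we have $Y'(s)-\la s\ge m+2\omega$. Since $|k-\la u|\le\omega+Mu\le2\omega$, part b) follows.

3)~ The rearrangement is linear, so $Y^\circ=F^\circ+W^\circ$. Here $W^\circ$ is again a Brownian motion, and the derivative $f^\circ$ of $F^\circ$ on $I$ is the cyclic shift of $f$. Thus $W'$ is $W^\circ$ plus the deterministic drift
$$
d\;:=\;f^\circ-f+4\omega\,\psi'\;,
$$
which is supported in $I$. By the Cameron--Martin formula,
\begin{equation}\label{cm}
P(Y\in A)\;=\;E\Big(1_A(Y')\,\exp\Big\{-\int_Id\;dW^\circ-\frac12\int_Id^2\,ds\Big\}\Big)\;.
\end{equation}
The function $f$ is monotone with oscillation at most $1$ on $I$. Hence $\int_I(f^\circ-f)^2\le2u$, and $\int_Id^2\le CM^2u^{2/3}$. Next, $\int_If^\circ dW^\circ=\int_If\,dW$, and $W-W^\circ$ vanishes at both ends of $I$. Integration by parts gives, on $\{\|W\|\le M\}$,
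$$
\Big|\int_I(f^\circ-f)\,dW^\circ\Big|\;=\;\Big|\int_I(W-W^\circ)\,df\Big|\;\le\;2Mu^{1/3}\;.
$$
On the same event, $|\int_I\psi'\,dW^\circ|\le CM$. So the exponent in (\ref{cm}) is at least $-CM^2u^{1/3}$ there, which proves (\ref{contig}).\halmos

Call a level $\la$ {\em regular} if almost surely it is not one of the exceptional levels in 2.1~c). By Fubini's theorem, almost every $\la$ is regular. For such $\la$, part b) says that $U(\la)$ is moved to $U(\la)+u$, up to a null set.

{\bf 3.2 Lemma: } For $M\ge1$, regular $|\la|\le M$ and intervals $B\subset[-\frac1{16},\frac1{16}]$,
$$
P(U(\la)\in B\,,\;\|W\|\le M)\;\le\;CM^6\,|B|\;.
$$

{\bf Proof: } For $|u|\le M^{-6}/16$, lemma 3.1 bounds the left hand side by $C\,P(U(\la)\in B+u)$. Average over these $u$, and use $\int P(U(\la)\in B+u)\,du\le|B|$.\halmos

The next lemma says that a jump of $\wh f$ is almost equally likely to fall into either half of the random window.

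{\bf 3.3 Lemma: } Let $\vep$ be small and $M:=\log^2(1/\vep)$. For regular $|\la|\le M$, the probabilities
$$
P_+(\la):=P(0<U(\la)\le\vep\tau)\;,\qquad P_-(\la):=P(-\vep\tau<U(\la)\le0)
$$
satisfy $\;|P_+(\la)-P_-(\la)|\le CM^{10}\vep^{4/3}$.

{\bf Proof: } 1)~ We drop $\la$ from the notation. Let $\Omega_M:=\{\|W\|\le M,\;\tau\le M\}$. By lemma 2.2, $P(\Omega_M^c)\le Ce^{-cM}\le C\vep^2$. Put $\beta:=M^2\vep^{4/3}$. Lemma 3.2 gives
\begin{equation}\label{small}
P_\pm\le CM^7\vep\;,\qquad P(|U|\le2\beta)\le CM^8\vep^{4/3}\;.
\end{equation}

2)~ The event $\Omega_M\cap\{0<U\le\vep\tau\}$ is covered by the events
$$
D_j:=\Omega_M\cap\{(j-1)\beta<U\le j\beta\,,\;\;\vep\tau>(j-1)\beta\}\;,\qquad1\le j\le\lceil\vep M/\beta\rceil\;.
$$
On $D_j$ we apply lemma 3.1 with $u=(3-2j)\beta$. Note that $|u|\le3\vep M$. By 3.1~a) and 2.1~b), the length $\tau'$ of the shifted path satisfies
$$
\vep\tau'\;\ge\;\vep\tau-C\vep\,M|u|^{1/3}\sqrt\tau\;\ge\;\vep\tau-CM^{11/6}\vep^{4/3}\;\ge\;\vep\tau-\beta
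$$
for small $\vep$. So on $D_j$ the path $Y'$ belongs to the set
$$
A_j:=\{(2-j)\beta<U\le(3-j)\beta\,,\;\;\vep\tau>(j-2)\beta\}\;.
$$
By (\ref{contig}), $P(D_j)\le e^\delta P(A_j)$ with $\delta:=CM^{7/3}\vep^{1/3}$.

3)~ The sets $A_j$ are disjoint, and contained in $\{-\vep\tau<U\le2\beta\}$. Therefore
$$
P_+\;\le\;e^\delta\big(P_-+P(|U|\le2\beta)\big)+C\vep^2\;\le\;P_-+CM^{10}\vep^{4/3}
$$
by (\ref{small}). For the reverse inequality, shift $(-j\beta,-(j-1)\beta]$ onto $((j-3)\beta,(j-2)\beta]$ and argue in the same way.\halmos

We also need that the window contains a large jump with probability of order $\vep$. We use the following fact from [G~83], see also [PR~12]: the convex minorant of Brownian motion on a compact interval is almost surely piecewise linear, with vertices accumulating only at the two endpoints.

{\bf 3.4 Lemma: } There are constants $\gamma\in(0,\frac14]$ and $c>0$ such that for all $f\in\calf$ and $0<\vep\le\frac18$
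$$
P\big(\wh f(-\vep\tau)\le\la_0-\gamma\,,\;\;\wh f(\vep\tau)\ge\la_0+\gamma\big)\;\ge\;c\,\vep\;.
$$

{\bf Proof: } 1)~ Let $B_0$ be the set of paths $Z$ on $[-1,1]$ with $\|Z\|\le M_0$ for which some $U\in[-\frac1{16},\frac1{16}]$ satisfies
$$
Z(s)-Z(U)\ge\gamma|s-U|\quad\mbox{on }[-1,1]\;,\qquad Z(\pm1)-Z(U)\ge1\;.
$$
With positive probability, the minimizer of Brownian motion on $[-1,1]$ lies in $(-\frac1{16},\frac1{16})$ and the minimum is more than $1$ below both endpoint values. The minimizer is almost surely unique. By the fact just quoted, the convex minorant has nonzero slopes on both sides of it. Hence $B_0$ has positive Wiener measure for suitable constants $\gamma\le\frac14$ and $M_0$.

2)~ Take $Z(s):=Y(s)-\la_0s$. On $[-1,1]$ its drift is bounded by $\frac32$. By the Cameron--Martin formula and the Cauchy--Schwarz inequality, $P(Z\in B_0)\ge c$. By (\ref{level}), the event
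$$
\{Z(s)-Z(1)\ge\tfrac14(s-1)-\tfrac12\;\mbox{ for all }s>1\}
$$
contains an event of probability $1-e^{-1/4}$ which depends only on the increments of $W$ after time $1$. The same holds to the left of $-1$. By independence, there is an event $B$ with $P(B)\ge c$ on which $\|W\|\le M_1$, for a constant $M_1\ge1$, and $Z(s)-Z(U)\ge\gamma|s-U|$ on all of $\R$. On $B$, the point $U$ minimizes $Y(s)-\la s$ for all $|\la-\la_0|\le\gamma$.

3)~ Apply lemma 3.1 on $B$, with $M=M_1$ and any $|u|\le\frac1{16}$. The point $U+u$ minimizes $Y'(s)-\la s$ for all $|\la-\la_0|\le\gamma$. The oscillation of $Y'$ on $[-1,1]$ is bounded by a constant, and the line of slope $\la_0$ through $(U+u,Y'(U+u))$ is a minorant of $Y'$. So $\Delta'(1)\le C$. It follows that $\Delta'(r)\le Cr$ for $r\le1$, and that $\tau'\ge\tau_0$ for a constant $\tau_0\in(0,1]$.

If $|U+u|<\vep\tau_0$, the path $Y'$ therefore belongs to the set $A$ described in the lemma. By (\ref{contig}),
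$$
P(A)\;\ge\;c\;P\big(B\cap\{|U+u|<\vep\tau_0\}\big)\;.
$$
Integrate over $|u|\le\frac1{16}$. This gives $\frac18P(A)\ge c\,\vep\tau_0\,P(B)$.\halmos

\section*{4~ Convergence of convex minorants}

In this section $f_k\in\calf$, with primitives $F_k$. Let $Y_k$ be diagrams which are finite exactly where $F_k$ is. We write $\wh f_k$ and $\wt f_k$ for the estimators computed from $Y_k$ with noise level $\si_k$.

{\bf 4.1 Lemma: } Suppose that $f_k\to f$ pointwise. Suppose that almost surely $\si_k\to1$ and
\begin{equation}\label{approx}
|Y_k(s)-F_k(s)-W(s)|\;\le\;\eta_k\,\big(1+|s|+F_k(s)\big)\quad\mbox{on }\{F_k<\infty\}\;,\qquad\eta_k\to0\;.
\end{equation}
Then $\wh f_k(0)\to\wh f(0)$ and $\wt f_k(0)\to\wt f(0)$ almost surely, where the limits are computed from $Y=F+W$ with noise level $1$.

{\bf Proof: } 1)~ Let $J$ be the interior of $\{F<\infty\}$. We have $Y_k\to Y$ pointwise on $J$. For $t\in J$, the value $\check Y(t)$ is the infimum at $t$ of the chords of $Y$ with endpoints in $J$. Hence $\limsup_k\check Y_k(t)\le\check Y(t)$.

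2)~ Put $m(\la):=\inf_s(Y(s)-\la s)$, and define $m_k$ in the same way. Since $W(s)=o(|s|)$, the concave upper semicontinuous function $m$ is finite on the open interval $\Lambda:=(f(-\infty),f(\infty))$, and equals $-\infty$ outside its closure. Hence for all $t$
$$
\check Y(t)=\sup_{\la\in\Lambda}\,\{\la t+m(\la)\}\;.
$$
Fix $\la\in\Lambda$. By monotonicity of $f_k$ and (\ref{approx}), there are $b>0$ and $R$ such that $Y_k(s)-\la s\ge b|s|$ for $|s|\ge R$ and all large $k$. If $s_k\to s$, then Fatou's lemma gives $\liminf F_k(s_k)\ge F(s)$, and so $\liminf Y_k(s_k)\ge Y(s)$. Together these facts give $\liminf m_k(\la)\ge m(\la)$. Thus $\liminf_k\check Y_k(t)\ge\check Y(t)$ for every $t$.

3)~ So $\check Y_k\to\check Y$ except possibly at the endpoints of $J$. By convexity, the convergence is locally uniform in $J$. By lemma 2.2, $\check Y$ is differentiable at $0$, whence $\wh f_k(0)\to\wh f(0)$. Next, $\Delta_k(r)\to\Delta(r)$ for all but two values of $r$. We have $\Delta(r)<\sqrt r$ for $r<\tau$ by 2.1~a), and $\Delta(r)>\sqrt r$ for $r>\tau$. Hence $\tau_k\to\tau$. Since $\pm\vep\tau\in J$, also $\wt f_k(0)\to\wt f(0)$.\halmos

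For uniform integrability we shall use the bound
\begin{equation}\label{ui}
|\wh f_k(0)|+|\wt f_k(0)|\;\le\;2\,\big(|\wh f_k(\tfrac12)|+|\wh f_k(-\tfrac12)|+\si_k\big)\;.
\end{equation}
If $\vep\tau_k\le\frac12$, it follows from monotonicity of $\wh f_k$. Otherwise $\tau_k>1$, and it follows from 2.1~a).

{\bf 4.2 Remark: } Let $q>2$. Suppose that random processes $w_k$ with $w_k(0)=0$ satisfy
\begin{equation}\label{mom}
E\sup_{|s-v|\le r}|w_k(s)-w_k(v)|^q\;\le\;Cr^{q/2}\qquad\mbox{for all $v\in\R$ and $r\ge\tfrac18$}\;.
\end{equation}
Summing over dyadic values of $r$, we obtain
\begin{equation}\label{mom2}
E\sup_{|s-v|\ge R}\Big|\frac{w_k(s)-w_k(v)}{s-v}\Big|^q\;\le\;CR^{-q/2}\;,\qquad R\ge\tfrac18\;.
\end{equation}
Suppose also that $w_k$ converges in law to $W$ on compact sets. By Skorohod's representation and (\ref{mom2}), we can realize these processes on one space so that, along a subsequence,
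\begin{equation}\label{weighted}
\sup_s\,\frac{|w_k(s)-W(s)|}{1+|s|}\;\to\;0\qquad\mbox{almost surely.}
\end{equation}

\section*{5~ Proofs of the theorems of section 1}

{\bf 5.1 Proof of theorem 1.1: } 1)~ By (\ref{norm}) we may assume $t=0$, $\si=1$ and $f\in\calf$. Constants may now depend on $p$. Write $\ell(x)=|x|^p$, $\;x_0=\wh f(0)$ and $x_\pm=\wh f(\pm\vep\tau)$. By 2.1~a) and 2.2, the variable
$$
\zeta:=\max(|x_-|,|x_+|)\;\le\;|x_0|+2\tau^{-1/2}
$$
has a Gaussian tail, uniformly in $f$ and $\vep$. We first study the midpoint of $x_-$ and $x_+$. Decompose
\begin{equation}\label{decomp}
\ell\Big(\frac{x_-+x_+}2\Big)-\ell(x_0)\;=\;-\,\Gamma(x_-,x_+)\;+\;\frac12\big\{\ell(x_+)+\ell(x_-)-2\ell(x_0)\big\}\;,
\end{equation}
where $\Gamma(x,y):=\frac12\{\ell(x)+\ell(y)\}-\ell(\frac{x+y}2)\ge0$.

2)~ By convexity of $\ell$, the value $\Gamma(x,y)$ increases when the interval $[x,y]$ is enlarged. By strict convexity, $\Gamma(\la_0-\gamma,\la_0+\gamma)$ is bounded away from $0$ for $|\la_0|\le\frac12$. So lemma 3.4 gives
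$$
E\,\Gamma(x_-,x_+)\;\ge\;c\,\vep\;.
$$

3)~ By (\ref{switch}) and Fubini's theorem,
$$
E\big\{\ell(x_+)+\ell(x_-)-2\ell(x_0)\big\}\;=\;\int\ell'(\la)\,\big(P_+(\la)-P_-(\la)\big)\,d\la\;.
$$
Let $M=\log^2(1/\vep)$. By lemma 3.3, the levels $|\la|\le M$ contribute at most $CM^{p+10}\vep^{4/3}$. The other levels contribute at most $2E(\zeta^p;\,\zeta>M)\le C\vep^2$. Both bounds are $o(\vep)$, uniformly in $f$. Hence there are $\vep_0,c_1>0$ such that
$$
E\,\ell\Big(\frac{\wh f(-\vep\tau)+\wh f(\vep\tau)}2\Big)\;\le\;E\,\ell(x_0)-c_1\vep\qquad\mbox{for all $\vep\le\vep_0$ and $f\in\calf$}\;.
$$

4)~ We have $\wt f(0)=\int_0^1\frac12\{\wh f(-v\vep\tau)+\wh f(v\vep\tau)\}\,dv$. Jensen's inequality and step 3) give
\begin{equation}\label{gain}
E\,\ell(\wt f(0))\;\le\;E\,\ell(\wh f(0))-c_1\vep/2\;.
\end{equation}
Since $E\,\ell(\wh f(0))\le C$ on $\calf$, the theorem follows with $\kappa=c_1/(2C)$. We note from (\ref{gain}) that the risk of $\wh f(0)$ is strictly positive.\halmos

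{\bf 5.2 Proof of theorem 1.2: } 1)~ Extend the errors to an iid sequence indexed by the integers. After the normalization (\ref{norm}) at $t=i-\frac12$, the diagram is $F+w$ with $f\in\calf$. Here $w$ is the polygonal partial sum process of the errors, centred at $t$ and rescaled by $a_i$ in time and by $\sqrt{a_i}$ in space. Since $a_i\ge\frac12$, the inequalities of Doob and Rosenthal give (\ref{mom}), with a constant depending only on the error law. By 2.1~d) with $v=\frac34$ and $u=-\frac34$, and by (\ref{mom2}), the right hand side of (\ref{ui}) is bounded in $L^q$. Undoing the normalization, we obtain
\begin{equation}\label{rate}
E|\wh\theta_i-\theta_i|^r+E|\wt\theta_i-\theta_i|^r\;\le\;C\si^ra_i^{-r/2}\;,\qquad1\le r\le q\;.
\end{equation}

2)~ Suppose that a) fails. Then there is a sequence of counterexamples in which $a_i\to\infty$. By Helly's theorem we may assume that their normalized functions $f_k$ converge pointwise to some $f\in\calf$. Donsker's theorem and remark 4.2 give (\ref{weighted}) along a subsequence, and hence (\ref{approx}). By lemma 4.1 and uniform integrability, both normalized risks converge to the corresponding risks in white noise with signal $f$. By 5.1, the ratio of the limits is well defined and at most $1-\kappa\vep<\rho$. This is a contradiction.

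3)~ Let $N$ be a positive integer. If $a_i<N$, then either $i$ is one of the first or last $N$ indices, or $\theta_{i+N}-\theta_{i-N}>\si/\sqrt N$. These differences sum to at most $2N(\theta_n-\theta_1)$. Hence
\begin{equation}\label{count}
\#\{i:a_i<N\}\;\le\;2N+2N^{3/2}\,(\theta_n-\theta_1)/\si\;.
\end{equation}
Part b) follows from a) for the indices with $a_i\ge N_0$, and from (\ref{rate}) and (\ref{count}) for the others.\halmos

{\bf 5.3 Proof of theorem 1.3: } 1)~ Constants may now depend on $V$ and $\si$. Since the errors are Gaussian, (\ref{rate}) holds for all $r\ge1$. Group the indices by the dyadic size of $a_i$ and use (\ref{count}). Uniformly over the class,
\begin{equation}\label{sums}
\sum_iE|\wh\theta_i-\theta_i|^r\;\le\;C\sum_{N=1,2,4,\ldots}N^{-r/2}\min(n,N^{3/2})\;\le\;
\left\{\begin{array}{ll}Cn^{1-p/3}&\mbox{for }r=p\;,\\ C&\mbox{for }r=4\;.\end{array}\right.
\end{equation}
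In particular $R_n=O(n^{-p/3})$.

2)~ In the problem defining $\phi(T)$, truncation and increasing rearrangement of an estimator do not increase the loss. So the decision space can be taken equal to the parameter set, which is compact in $L^p$. The experiment is dominated, and the loss is bounded and continuous. In this situation the minimax theorem (see [S~85]) says that $\phi(T)$ is the supremum of the Bayes risks over all priors.

Cut $[0,T+T']$ into the segments $[0,T]$ and $(T,T+T']$. Take independent priors on nondecreasing maps of each segment into its closure. Their product is a prior for the problem on $[0,T+T']$. The noise on the two segments is independent and the loss is additive, so the Bayes risks add. Hence
$$
\phi(T+T')\;\ge\;\phi(T)+\phi(T')\;.
$$
Since $\phi>0$, Fekete's lemma gives $\phi(T)/T\to C_p\in(0,\infty]$ as $T\to\infty$.

3)~ Let $R_n'$ be the minimax risk for nondecreasing $f:[0,1]\to[0,V]$ in white noise of level $\si/\sqrt n$, under the loss $\int_0^1|f^*-f|^p$. Brownian scaling gives
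$$
R_n'=\Big(\frac{V\si^2}n\Big)^{p/3}\;\frac{\phi(T_n)}{T_n}\;,\qquad T_n:=\Big(\frac{nV^2}{\si^2}\Big)^{1/3}\;.
$$
By adding Brownian bridges to regression data we can simulate the white noise model for the step function with values $\theta_i$. Averaging an estimator over the $n$ cells then shows $R_n\le R_n'$.

Conversely, the increments over the cells in white noise are regression data for the cell means of $f$. The step function of these means is within $Vn^{-1/p}$ of $f$ in $L^p$. Hence $(R_n')^{1/p}\le R_n^{1/p}+Vn^{-1/p}$, and the last term is $o(n^{-1/3})$ since $p<3$. With step 1), this proves $C_p<\infty$ and part a).

4)~ By theorem 1.2~b), $R_n\le r_n(\wt\theta)\le\rho\,r_n(\wh\theta)+O(1/n)$. This proves b) for $\wh\theta$. For the truncated estimator, restrict $\theta$ to values in $[\delta,V-\delta]$. Truncation then lowers $|\wh\theta_i-\theta_i|^p$ by at most $\delta^{p-4}|\wh\theta_i-\theta_i|^4$. By (\ref{sums}) it lowers the averaged risk by $O(1/n)$. Apply the result for $\wh\theta$ with $V-2\delta$ in place of $V$, use a), and let $\delta\to0$.\halmos

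{\bf 5.4 Proof of theorem 1.4: } 1)~ Suppose that a) fails. Then there is a sequence of counterexamples with $N\to\infty$ and $N/n\to0$. We normalize by (\ref{norm}), and may assume $f_k\to f\in\calf$ and $N\ge4$. We suppress the index $k$ on $n,N,g,t,a$.

Let $G$ be the distribution function of $g$. Extend the uniform sample $G(X_1),\ldots,G(X_n)$ periodically to the real line. Let $\nu(y)$ be the number of its points between $G(t)$ and $G(t)+yN/n$, counted negatively for $y<0$. Put
$$
w_k(y):=\frac{Ny-\nu(y)}{\sqrt N}\;,\qquad L_k(s):=\frac nN\,\big(G(t+as)-G(t)\big)\;.
$$
Where $F_k$ is finite, the normalized diagram satisfies
\begin{equation}\label{timechange}
L_k(s)=s-\frac{F_k(s)}{\sqrt N}\;,\qquad Y_k(s)=\frac{Ns-\nu(L_k(s))}{\sqrt N}=F_k(s)+w_k(L_k(s))\;.
\end{equation}

2)~ Since $N\to\infty$ and $N/n\to0$, the local empirical process $w_k$ converges in law to $W$ on compact sets. It satisfies (\ref{mom}) for every $q>2$. For arcs of mass at most $\frac12$, this follows from the inequalities of Doob and Rosenthal, applied to the centred count divided by one minus the mass, which is a martingale. Longer arcs reduce to these by periodicity. So we may assume (\ref{weighted}).

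By (\ref{timechange}), $|L_k(s)-s|\le F_k(s)/\sqrt N$. Hence
$$
\sup_s\;\frac{|W(L_k(s))-W(s)|}{1+|s|+F_k(s)}\;\to\;0\;.
$$
Indeed, where the denominator is bounded we use continuity of $W$, and where it is large we use $W(y)=o(|y|)$. Together with (\ref{weighted}) this gives (\ref{approx}).

3)~ We bound the slopes. Let $v=\frac34$ and $s\le\frac12$ with $F_k(s)<\infty$. Since $f_k\le1$ on $(-\infty,v]$, we have
$$
L_k(v)-L_k(s)\;\ge\;y:=(1-N^{-1/2})(v-s)\;\ge\;\tfrac18\;.
$$
As $\nu$ is nondecreasing, (\ref{timechange}) gives
$$
Y_k(v)-Y_k(s)\;\le\;(v-s)+w_k(L_k(v))-w_k(L_k(v)-y)\;.
$$
By 2.1~d) and (\ref{mom2}), the positive part of $\wh f_k(\frac12)$ is bounded in every $L^q$. For $u=-\frac34$ and $s\ge-\frac12$ we use $L_k(s)-L_k(u)\le(1+N^{-1/2})(s-u)$ in the same way. This bounds the negative part of $\wh f_k(-\frac12)$.

The normalized noise level is $\si_k=\wh\si/\si$, and $\si_k^2=1-\wh f_k(0)/\sqrt N$. So $\si_k$ is bounded in every $L^q$, and $\si_k\to1$ almost surely along a subsequence. Lemma 4.1, (\ref{ui}) and 5.1 now give a contradiction, exactly as in step 2) of 5.2. This proves a).

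4)~ For b), take any sequence $g_n\in{\cal G}_n$, with local scales $a_n$ at $t$. By monotonicity, $g_n\to g_0$ at the continuity points of $g_0$, and $g_n(t_n)\to g_0(t)>0$ whenever $t_n\to t$.

For each small fixed $r$, the difference $g_n(t-r)-g_n(t+r)$ stays bounded away from $0$, while $\si/\sqrt r\to0$. Hence $a_n\to0$. For $r=K/n$ with $K$ fixed, the difference tends to $0$, while $\si/\sqrt r\to(g_0(t)/K)^{1/2}$. Hence $na_n\to\infty$. So $N\to\infty$ and $N/n\to0$, and a) applies for all large $n$. Since the sequence was arbitrary, b) follows.\halmos

\vskip0.8cm
{\Large\bf References}

\small
[BDS 19]\quad Banerjee, M., Durot, C., Sen, B.: Divide and conquer in nonstandard problems and the super-efficiency phenomenon. Ann.\ Statist.\ {\bf 47}, 720--757 (2019).

[B 89]\quad Birg\'e, L.: The Grenander estimator: a nonasymptotic approach. Ann.\ Statist.\ {\bf 17}, 1532--1549 (1989).

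[B 70]\quad Brunk, H.: Estimation of isotonic regression. In: Puri, M.\ (Ed.): Nonparametric techniques in statistical inference. Cambridge Univ.\ Press 1970.

[C 11]\quad Cator, E.: Adaptivity and optimality of the monotone least-squares estimator. Bernoulli {\bf 17}, 714--735 (2011).

[C 14]\quad Chatterjee, S.: A new perspective on least squares under convex constraint. Ann.\ Statist.\ {\bf 42}, 2340--2381 (2014).

[DL 92]\quad Donoho, D., Low, M.: Renormalization exponents and optimal pointwise rates of convergence. Ann.\ Statist.\ {\bf 20}, 944--970 (1992).

[G 56]\quad Grenander, U.: On the theory of mortality measurement II. Skand.\ Aktuarietidskr.\ {\bf 39}, 125--153 (1956).

[G 83]\quad Groeneboom, P.: The concave majorant of Brownian motion. Ann.\ Probab.\ {\bf 11}, 1016--1027 (1983).

[G 85]\quad Groeneboom, P.: Estimating a monotone density. In: Le Cam, L., Olshen, R.\ (Eds): Proc.\ Berkeley Conference in honor of J.\ Neyman and J.\ Kiefer, Vol.\ II. Wadsworth 1985.

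[GJ 14]\quad Groeneboom, P., Jongbloed, G.: Nonparametric estimation under shape constraints. Cambridge Univ.\ Press 2014.

[HK 10]\quad H\"opfner, R., Kutoyants, Yu.: Estimating discontinuous periodic signals in a time inhomogeneous diffusion. Preprint, arXiv 2009, version of 22.02.2010.

[IH 81]\quad Ibragimov, I., Khasminskii, R.: Statistical estimation. Springer 1981.

[OF 17]\quad Oron, A., Flournoy, N.: Centered isotonic regression: point and interval estimation for dose-response studies. Stat.\ Biopharm.\ Res.\ {\bf 9}, 258--267 (2017).

[PR 12]\quad Pitman, J., Ross, N.: The greatest convex minorant of Brownian motion, meander, and bridge. Probab.\ Theory Related Fields {\bf 153}, 771--807 (2012).

[P 69]\quad Prakasa Rao, B.: Estimation of a unimodal density. Sankhy\=a A {\bf 31}, 23--36 (1969).

[S 63]\quad Sacks, J.: Generalized Bayes solutions in estimation problems. Ann.\ Math.\ Statist.\ {\bf 34}, 751--768 (1963).

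[SS 13]\quad Samorodnitsky, G., Shen, Y.: Is the location of the supremum of a stationary process nearly uniformly distributed? Ann.\ Probab.\ {\bf 41}, 3494--3517 (2013).

[S 85]\quad Strasser, H.: Mathematical theory of statistics. de Gruyter 1985.

[VL 03]\quad van der Vaart, A., van der Laan, M.: Smooth estimation of a monotone density. Statistics {\bf 37}, 189--203 (2003).

[Z 02]\quad Zhang, C.-H.: Risk bounds in isotonic regression. Ann.\ Statist.\ {\bf 30}, 528--555 (2002).

\end{document}
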